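\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bfD}{\mathbf D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[The sharp energy bound for type II vortices]{The sharp topological energy bound for the type II abelian Higgs model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
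For every coupling constant $\lambda>1$, we prove that the abelian Higgs energy of a configuration on $\R^2$ with topological degree $N$ is at least $|N|$ times the energy of the equivariant vortex of degree one. The bound is optimal in every degree, and it is attained only by the vacuum and by the vortices of degree $\pm1$. In particular, there is no minimiser when $|N|\geq2$. This proves the conjecture of Jaffe and Taubes on energy minimisers in the whole type II regime. Furthermore, we show that the excess energy controls a repulsive interaction between $|N|$ zeros of the scalar field, with the optimal exponential rate and a constant independent of $N$. The proof replaces the Bogomol'nyi identity by a calibration built from a distance function of the conformal metric $|\phi|^2|dx|^2$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

A \textit{configuration} $(A,\phi)$ on the plane is a real $1$-form $A=A_j\,dx^j$ together with a scalar field $\phi:\R^2\to\C$. With $\bfD_j=\partial_j-iA_j$ and $F=\partial_1A_2-\partial_2A_1$, its \textit{abelian Higgs energy}, or magnetic Ginzburg-Landau energy, at coupling $\lambda>0$ is
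\[
\cE[A,\phi]:=\tfrac12\int_{\R^2}\Bigl(|\bfD\phi|^2+F^2+\tfrac\lambda4(1-|\phi|^2)^2\Bigr)\,dx .
\]
By a \textit{finite-energy configuration} we mean a pair $(A,\phi)\in H^1_{\mathrm{loc}}(\R^2)$ with $\cE[A,\phi]<\infty$. Such a pair has an integrable \textit{vorticity} and an integer \textit{topological degree} \cite{Riviere,CzubakJerrard},
\[
\omega(A,\phi):=(1-|\phi|^2)F+2\Im(\overline{\bfD_1\phi}\,\bfD_2\phi),\qquad
\deg[A,\phi]:=\tfrac1{2\pi}\int_{\R^2}\omega(A,\phi)\,dx .
\]
All of these quantities are unchanged by gauge transformations $(A,\phi)\mapsto(A+d\chi,e^{i\chi}\phi)$.

The basic variational problem of the model is to find the least energy in each degree. At the self-dual coupling $\lambda=1$, Bogomol'nyi \cite{Bogomolny} wrote the energy as a sum of squares plus a multiple of the degree and obtained $\cE\geq\pi|\deg|$. Equality holds on a $2|N|$-dimensional moduli space in each degree $N$ \cite{JaffeTaubes}. This bound is the foundation for the stability theorem of Halavati \cite{Halavati}, and for the theorem of Zhao \cite{Zhao} that the gradient flow carries nearly minimising data to a minimiser.

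In the \textit{type II} regime $\lambda>1$, the Bogomol'nyi bound is no longer sharp. Vortices are expected to repel one another at every distance, so that the cheapest way to carry degree $N$ should be to send $|N|$ vortices infinitely far apart. Accordingly, Jaffe and Taubes conjectured that a minimiser exists only for $|N|\leq1$, and that it is rotationally symmetric; see \cite{JaffeTaubes} and the account in \cite{Riviere}. The candidate in degree one is the \textit{unit vortex}, the critical point given in polar coordinates $(r,\vartheta)$ by
\[
\phi^1=f(r)e^{i\vartheta},\qquad A^1=a(r)\,d\vartheta ,
\]
whose properties are recalled in Theorem \ref{thm:vortex}. We denote its energy by
\[
e_\lambda:=\cE[A^1,\phi^1].
\]
Our main result is that $e_\lambda$ takes over the role of Bogomol'nyi's constant $\pi$.

\begin{theorem}[Sharp topological bound]\label{thm:main}
Let $\lambda>1$. Every finite-energy configuration $(A,\phi)$ on $\R^2$ satisfies
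\begin{equation}\label{eq:main}
\cE[A,\phi]\geq e_\lambda\,\bigl|\deg[A,\phi]\bigr| .
\end{equation}
Equality holds if and only if, up to a translation and a gauge transformation, $(A,\phi)$ is the vacuum $(0,1)$, the unit vortex $(A^1,\phi^1)$, or its conjugate $(-A^1,\overline{\phi^1})$.
\end{theorem}

Superposing distant vortices shows that \eqref{eq:main} cannot be improved in any degree, which gives the conjecture.

\begin{corollary}[Jaffe-Taubes conjecture for type II minimisers]\label{cor:JT}
Let $\lambda>1$ and $N\in\Z$. Then
\[
\inf\bigl\{\cE[A,\phi]:\deg[A,\phi]=N\bigr\}=|N|\,e_\lambda .
\]
The infimum is attained if and only if $|N|\leq1$, in which case the minimiser is unique up to translations and gauge transformations.
\end{corollary}

\begin{remark}
In a constant applied field $H\geq0$, the Gibbs energy relative to the Meissner state is $\cE-2\pi H\deg$. By Theorem \ref{thm:main}, it is non-negative on all finite-energy configurations exactly when $H\leq e_\lambda/2\pi$. Thus Abrikosov's formula $H_{c_1}=e_\lambda/2\pi$ for the lower critical field of a bulk superconductor \cite{Abrikosov}, which comes from testing with a single vortex, is exact in the planar model for every $\lambda>1$.
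\end{remark}

The proof also measures the repulsion, without assuming that the vortices are far apart or that the energy is nearly minimal.

\begin{theorem}[Repulsion of vortices]\label{thm:repulsion}
Let $\lambda>1$. There is a constant $c_\lambda>0$, depending only on $\lambda$, with the following property. Let $(A,\phi)$ be a smooth finite-energy configuration of degree $N$, $|N|\geq2$, such that $|\phi|\leq1$ and $|\phi(x)|\to1$ as $|x|\to\infty$. Then $\phi$ has zeros $x_1,\dots,x_{|N|}$, not necessarily distinct, such that
\begin{equation}\label{eq:repulsion}
\cE[A,\phi]-|N|\,e_\lambda\geq c_\lambda\sum_{i=1}^{|N|}\frac{e^{-\ell_i}}{(1+\ell_i)^2},\qquad \ell_i:=\min_{j\neq i}|x_i-x_j| .
\end{equation}
\end{theorem}

\begin{remark}
The interaction energy of two unit vortices at a large distance $\ell$ is of order $\ell^{-1/2}e^{-\ell}$, see \cite{GS06}. The exponential rate in \eqref{eq:repulsion} is therefore optimal.
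\end{remark}

\begin{remark}
For $\lambda>1$ and $|N|\geq2$, no trajectory of the gradient flow can converge to a minimiser of degree $N$, in contrast with \cite[Theorem 1.1]{Zhao}. Suppose instead that a trajectory satisfies the hypotheses of Theorem \ref{thm:repulsion} at each time and starts with energy $|N|e_\lambda+\delta$, where $\delta$ is small. Since the energy does not increase, there are at all times $|N|$ zeros at mutual distances at least $\log\frac1\delta-2\log\log\frac1\delta-O_\lambda(1)$, uniformly in $N$.
\end{remark}

\begin{remark}
Our results concern global minimisers. Non-symmetric critical points exist in the type II regime \cite{TingWei}, and we do not address whether a critical point with $|N|\geq2$ can be a local minimiser.
\end{remark}

\subsection{Previous results}

Equivariant vortices of every degree were constructed and studied by Plohr \cite{Plohr} and Berger-Chen \cite{BergerChen}. Their uniqueness within the equivariant class was recently proved for all $\lambda$ by Murakami \cite{Murakami}. Numerical evidence for repulsion at all distances goes back to Jacobs-Rebbi \cite{JacobsRebbi}. Gustafson-Sigal \cite{GS00} showed that the unit vortex is linearly stable, and that equivariant vortices with $|N|\geq2$ are unstable for $\lambda>1$; see \cite{WangWeiYe} for the Morse index when $N=2$. This excludes equivariant minimisers of higher degree, but leaves open the possibility of bound states with less symmetry.

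The closest predecessor of Corollary \ref{cor:JT} is the work of Rivi\`ere \cite{Riviere}, who treated the conjecture for sufficiently large $\lambda$ by asymptotic analysis; see also Pacard-Rivi\`ere \cite{PacardRiviere}. In the same limit, the vortex ball constructions of Jerrard \cite{Jerrard} and Sandier \cite{Sandier} give lower bounds proportional to the degree which are sharp to leading order in $\log\lambda$, see \cite{SandierSerfaty}. Our argument uses no small or large parameter.

For the model without magnetic field, Mironescu \cite{Mironescu} proved the symmetry of entire solutions of degree one. In 2026, the minimality of the degree-one vortex in a disc was proved by Chen-Liu-Wei-Yang \cite{CLWY} and Ignat-Nguyen \cite{IgnatNguyen}, and stable entire solutions with modulus tending to one were classified by Liu-Zhao \cite{LiuZhao}. In that model vortices repel logarithmically. Here the repulsion is exponentially weak, and it competes with an attraction which cancels it exactly at $\lambda=1$.

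Several of our tools come from elsewhere. The dual form of the magnetic energy is the variational form of the London equation, as in \cite{SandierSerfaty}. The metric $|\phi|^2|dx|^2$ was introduced for self-dual vortices by Baptista \cite{Baptista}. Proposition \ref{prop:GB} is a version, with several centres, of the inequality of Fiala \cite{Fiala} and Hartman \cite{Hartman} for the length of geodesic circles. Integrating that inequality against a function of the distance is a technique from the theory of stable minimal surfaces, due to Pogorelov, Colding-Minicozzi and Castillon; see \cite{BerardCastillon}. Zeros of negative index are paired off by a minimal connection in the sense of Brezis-Coron-Lieb \cite{BCL}. What is new is the calibration in Section \ref{sec:calibration} which joins these tools, and the inequalities in Section \ref{sec:profile} which give it a sign.

\subsection{Outline of the article}

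Conjugation $(A,\phi)\mapsto(-A,\overline\phi)$ preserves the energy and reverses the degree, and a configuration of zero energy is gauge-equivalent to the vacuum. We may therefore assume $N\geq1$.

Section \ref{sec:prelim} fixes notation. In Section \ref{sec:degree} we reduce to configurations with finitely many zeros $z$, of indices $n_z=\pm1$. Writing $\rho=|\phi|$ and completing two squares, one has formally, for any function $h$,
\begin{equation}\label{eq:dual}
\cE[A,\phi]\geq2\pi\sum_zn_zh(z)+\tfrac12\int_{\R^2}\Bigl(|\nabla\rho|^2+\tfrac\lambda4(1-\rho^2)^2-\frac{|\nabla h|^2}{\rho^2}-h^2\Bigr)\,dx .
\end{equation}
The Bogomol'nyi bound is the choice $h=\frac12-\frac12\rho^2$. We take instead $h=c-\frac12\theta\rho^2$, where the coefficients $c$ and $\theta$ are functions of a distance $u$ from the zeros, measured in the metric $\rho^2|dx|^2$. In Section \ref{sec:calibration} we choose them so that the integrand in \eqref{eq:dual} is exactly a quadratic form plus a geometric term. In Section \ref{sec:profile} we prove the inequalities for the vortex profile which make the quadratic form non-negative. In Section \ref{sec:distance} we bound the geometric term, through the Gauss-Bonnet theorem, by the number of components of the sublevel sets of $u$. We also choose $u$ so that this number never exceeds the enclosed degree. The theorems are deduced in Section \ref{sec:proof}, and Appendix \ref{sec:approx} contains the approximation argument.

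\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

The coupling $\lambda>1$ is fixed from now on, and constants implicit in $\lesssim$ may depend on it. For a smooth configuration we write $\rho:=|\phi|$. Where $\rho>0$ we set
\[
v:=\rho^{-2}\Im(\overline\phi\,\bfD\phi),\qquad Y:=(v_2,-v_1).
\]
If $\phi=\rho e^{i\varphi}$ locally, then $v=d\varphi-A$. Hence, on $\{\rho>0\}$,
\begin{equation}\label{eq:polar}
|\bfD\phi|^2=|\nabla\rho|^2+\rho^2|Y|^2,\qquad \Div Y=-F,
\end{equation}
and smooth critical points of $\cE$ satisfy there
\begin{equation}\label{eq:EL}
\Delta\rho=\rho|Y|^2-\tfrac\lambda2(1-\rho^2)\rho,\qquad \nabla F=-\rho^2Y .
\end{equation}

\subsection{The unit vortex}

We use the following facts from \cite{Plohr,BergerChen}; see also \cite[Section 2.1]{GS00} and \cite[Section 2]{Murakami}.

\begin{theorem}[Properties of the unit vortex]\label{thm:vortex}
There is a smooth critical point $(A^1,\phi^1)=(a\,d\vartheta,fe^{i\vartheta})$ of $\cE$ such that $0<f,a<1$ and $f',a'>0$ on $(0,\infty)$. The ratios $f/r$ and $a/r^2$ have positive limits at $r=0$, and $1-f$, $f'$, $1-a$, $a'$ decay exponentially as $r\to\infty$.
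\end{theorem}

Since the configuration is smooth, $f/r$ and $a/r^2$ extend to smooth even functions of $r$. We work with the positive, exponentially decaying functions
\[
U:=\frac{f'}f,\qquad V:=\frac{1-a}r,\qquad B:=\frac{a'}r,\qquad P:=\frac{1-f^2}2 .
\]
For the unit vortex we have $Y=V\nabla r$ and $F=B$, so \eqref{eq:EL} and the definitions give
\begin{equation}\label{eq:ODE}
U'=-\frac Ur+V^2-U^2-\lambda P,\qquad V'=-\frac Vr-B,\qquad B'=-f^2V,\qquad P'=-f^2U .
\end{equation}
The following combinations will recur:
\begin{equation}\label{eq:defs}
\begin{aligned}
\tau&:=U/V, &\qquad \sigma&:=V-U, &\qquad Q&:=V^2-U^2, &\qquad T&:=\lambda P-\tau B-Q,\\
\alpha&:=\tfrac1r-V, & \Gamma&:=B/V, & K&:=2\alpha+\Gamma, & \Lambda&:=2\sigma+K .
\end{aligned}
\end{equation}
Note that $\alpha=a/r>0$ and $\Lambda=2(\frac1r-U)+\Gamma$. Finally, we set
\begin{equation}\label{eq:mu}
\mu:=\frac r2\bigl(f^2Q+\lambda P^2-B^2\bigr),\qquad m:=\frac\mu{f^2}.
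\end{equation}
Thus $-\mu/r$ is the radial component of the stress tensor of the vortex. Near $r=0$, the functions $\sigma,\alpha,\Gamma,\mu$ are smooth and odd, while $\tau,Q,T$ are smooth and even, with $\tau(0)=1$.

\begin{lemma}[Differential identities]
On $(0,\infty)$ we have
\begin{gather}
\tau'=-\frac TV,\qquad (rV)'=-\Gamma\,rV,\qquad \Bigl(\frac{f^2V}r\Bigr)'=-\Lambda\,\frac{f^2V}r, \label{eq:id1}\\
Q'=-2Q\bigl(\tfrac1r+\Gamma\bigr)+2UT,\qquad (T+Q)'=\Gamma T-(\lambda-1)f^2U, \label{eq:id2}\\
(f^2V^2-B^2)'=2f^2V^2\bigl(U-\tfrac1r\bigr),\qquad (f^2U^2-\lambda P^2)'=2f^2U\bigl(V^2-\tfrac Ur\bigr), \label{eq:id3}\\
\Bigl(\frac\mu r\Bigr)'=-\frac{f^2Q}r,\qquad m'=m\bigl(\tfrac1r-2U\bigr)-Q. \label{eq:id4}
\end{gather}
\end{lemma}

\begin{proof}
The identities \eqref{eq:id1} and \eqref{eq:id3} follow from \eqref{eq:ODE} and $(f^2)'=2Uf^2$. For \eqref{eq:id2}, differentiate $Q=V^2(1-\tau^2)$ and $T+Q=\lambda P-\tau B$. Subtracting the two identities in \eqref{eq:id3} gives the first identity in \eqref{eq:id4}, and the second is equivalent to it.
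\end{proof}

\section{Topological degree}\label{sec:degree}

We call a configuration \textit{tame} if it is smooth, if all zeros of $\phi$ are non-degenerate, and if $|\phi|=1$ and $\bfD\phi=0$ outside a compact set. The zero set $\cZ$ is then finite. It splits as $\cZ_+\cup\cZ_-$ according to the sign $n_z=\pm1$ of the Jacobian of $\phi$ at $z$.

\begin{lemma}[Flux identity]\label{lem:flux}
Let $(A,\phi)$ be tame. Then $Y$ and $F$ are integrable and compactly supported, and every locally Lipschitz function $h$ satisfies
\begin{equation}\label{eq:flux}
\int_{\R^2}\bigl(Fh-Y\cdot\nabla h\bigr)\,dx=2\pi\sum_{z\in\cZ}n_zh(z).
\end{equation}
Furthermore, $\deg[A,\phi]=\#\cZ_+-\#\cZ_-$.
\end{lemma}

\begin{proof}
Outside a compact set $Y=0$, and so $F=0$. Near a zero $z$ we have $Y=O(|x-z|^{-1})$. The flux of $Y$ through a small circle around $z$ is the circulation of $v=d\varphi-A$, which tends to $2\pi n_z$ as the radius shrinks. Integrating $\Div(hY)=Y\cdot\nabla h-Fh$ outside these circles gives \eqref{eq:flux}. Since $\omega=F+\operatorname{curl}\Im(\overline\phi\,\bfD\phi)$, the choice $h=1$ gives the formula for the degree.
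\end{proof}

Tame configurations suffice for our purposes by the next lemma, which is proved in Appendix \ref{sec:approx}.

\begin{lemma}[Approximation by tame configurations]\label{lem:approx}
For every finite-energy configuration $(A,\phi)$ there are tame configurations $(A_k,\phi_k)$ of the same degree with $\cE[A_k,\phi_k]\to\cE[A,\phi]$. If $(A,\phi)$ is smooth, they can be chosen to converge to it in $C^\infty_{\mathrm{loc}}$. If in addition $|\phi|\to1$ at infinity, then also $|\phi_k|\to|\phi|$ uniformly on $\R^2$.
\end{lemma}

\section{Calibration structure}\label{sec:calibration}

In the metric $|\phi^1|^2|dx|^2$, the distance from the origin is
\[
s(r):=\int_0^rf(r')\,dr'=r+O(1).
\]
We regard every function of $r$ also as a function of $s\in[0,\infty)$. A prime always means $d/dr$, a dot means $d/ds=f^{-1}d/dr$, and square brackets denote evaluation at a given value of $s$. Smooth even functions of $r$ are smooth functions of $s$ up to $s=0$. This applies to
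\begin{equation}\label{eq:coeff}
\theta:=\frac{U-m}V,\qquad b:=fm,\qquad c:=B+\tfrac12\theta f^2,\qquad g:=c-\int_r^\infty\mu\,dr'=c-\int_s^\infty b\,ds' .
\end{equation}
At $\lambda=1$ these formulae would give $\theta=1$, $b=0$ and $c=g=\frac12$. We also define the \textit{interaction potential}
\[
\cW(\ell):=\pi\int_{\ell/2}^\infty b[s]\,ds .
\]

Differentiating $b=fm$ and $\theta=\tau-m/V$ by means of \eqref{eq:id1} and \eqref{eq:id4} yields
\begin{equation}\label{eq:theta}
\dot b=m\bigl(\tfrac1r-U\bigr)-Q,\qquad V\theta'=Q-T-\Lambda m .
\end{equation}
Since $\lambda P-\theta B=T+Q+\Gamma m$, it follows that
\begin{equation}\label{eq:linear}
\lambda P-\theta B+V\theta'=-2\dot b .
\end{equation}
All of the inequalities which we need for the vortex are collected in the following statement, proved in Section \ref{sec:profile}.

\begin{proposition}[Profile inequalities]\label{prop:profile}
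Let $\lambda>1$. Then
\begin{enumerate}
\item $b>0$, and $-\frac12\leq\theta\leq\theta_*$ for a constant $\theta_*<1$;
\item $\dot\theta^2\leq(\lambda-1)(1-\theta^2)$;
\item $g$ is non-increasing, and $2\pi g[0]=e_\lambda$;
\item $b$ and $\dot b$ decay exponentially, and $\cW(\ell)\gtrsim(1+\ell)^{-2}e^{-\ell}$ for all $\ell\geq0$.
\end{enumerate}
\end{proposition}

Granting this, we obtain a pointwise bound for the integrand in \eqref{eq:dual}.

\begin{proposition}[Calibration inequality]\label{prop:calibration}
Let $\varrho>0$ be a smooth function on $\R^2$, and let $u\geq0$ be a Lipschitz function with $|\nabla u|=\varrho$ almost everywhere. Evaluating all profile functions at $s=u(x)$, set
\begin{equation}\label{eq:h}
\nu:=\frac{\nabla u}\varrho,\qquad w:=\tfrac12(f^2-\varrho^2),\qquad h:=c-\tfrac12\theta\varrho^2=B+\theta w .
\end{equation}
Then, almost everywhere,
\begin{equation}\label{eq:calibration}
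|\nabla\varrho|^2+\tfrac\lambda4(1-\varrho^2)^2-\frac{|\nabla h|^2}{\varrho^2}-h^2\geq2\bigl(\dot b\,\varrho^2+b\,\nu\cdot\nabla\varrho\bigr)+(1-\theta^2)w^2 .
\end{equation}
\end{proposition}

\begin{proof}
Put $X:=\nabla\varrho-f'\nu$. By the chain rule $\nabla w=-\varrho X$, and $\dot B=-fV$, so
\begin{equation}\label{eq:gradh}
-\frac{\nabla h}\varrho=fV\nu+\theta X-\dot\theta w\nu .
\end{equation}
Moreover $\frac12(1-\varrho^2)=P+w$. The left-hand side of \eqref{eq:calibration} is therefore a quadratic polynomial in $(X,w)$, namely
\[
\bigl(\lambda P^2-B^2-f^2Q\bigr)+2(f'-\theta fV)\,\nu\cdot X+2\bigl(\lambda P-\theta B+V\theta'\bigr)w+\mathcal Q,
\]
where
\[
\mathcal Q:=|X|^2+(\lambda-\theta^2)w^2-|\theta X-\dot\theta w\nu|^2 .
\]
By \eqref{eq:mu} and \eqref{eq:id4}, the constant term is
\begin{equation}\label{eq:muprime}
\lambda P^2-B^2-f^2Q=2\mu'=2(bf)'=2(\dot bf^2+bf').
\end{equation}
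By \eqref{eq:coeff} and \eqref{eq:linear}, the linear terms are $2b\,\nu\cdot X-4\dot bw$. The constant and linear terms thus add up to
\[
2\dot b\,(f^2-2w)+2b\,(f'+\nu\cdot X)=2\bigl(\dot b\,\varrho^2+b\,\nu\cdot\nabla\varrho\bigr).
\]
Finally, Cauchy-Schwarz and Proposition \ref{prop:profile}(2) give
\[
|\theta X-\dot\theta w\nu|^2\leq\Bigl(\theta^2+\frac{\dot\theta^2}{\lambda-1}\Bigr)\bigl(|X|^2+(\lambda-1)w^2\bigr)\leq|X|^2+(\lambda-1)w^2,
\]
so that $\mathcal Q\geq(1-\theta^2)w^2$.
\end{proof}

\section{Estimates for the vortex profile}\label{sec:profile}

In this section we prove Proposition \ref{prop:profile}. Most steps consist of exhibiting a function which is non-increasing and vanishes at infinity, and which is therefore non-negative. The first lemma sharpens the inequality $U<V$ of Gustafson-Sigal \cite[Section 2.2]{GS00}.

\begin{lemma}[Monotonicity of $\tau$]\label{lem:tau}
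On $(0,\infty)$ we have $T\geq0$ and $0<\tau<1$. Consequently $U<V<\frac1r$, the functions $\sigma,Q,\Lambda,\mu$ are positive, and
\begin{equation}\label{eq:PB}
P\leq\tau B,\qquad T+Q\leq(\lambda-1)P .
\end{equation}
\end{lemma}

\begin{proof}
The function $\Phi:=rVf^2T=rf^2(\lambda PV-UB-QV)$ tends to zero as $r\to0$ and as $r\to\infty$. By \eqref{eq:id1} and \eqref{eq:id2},
\begin{equation}\label{eq:Phi}
\Phi'=rUVf^4\Bigl(2\bigl(\tau^{-1}-\tau\bigr)\,\frac{V/r+B}{f^2}-(\lambda-1)\Bigr).
\end{equation}
Suppose that $T<0$ on some maximal interval. On this interval $\tau$ is increasing, while $\Phi$ is negative and tends to zero at both ends. Hence it contains points $r_1<r_2$ with $\Phi'(r_1)<0<\Phi'(r_2)$. The factors $\tau^{-1}-\tau$ and $(V/r+B)/f^2$ are then both positive at $r_2$, and both are larger at $r_1$ than at $r_2$. By \eqref{eq:Phi} this forces $\Phi'(r_1)>0$, a contradiction.

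Thus $T\geq0$, and $\tau$ is non-increasing with $\tau(0)=1$. If $\tau(r_0)=1$ for some $r_0>0$, then $\tau=1$ and $\Phi=0$ on $(0,r_0)$, which contradicts \eqref{eq:Phi}. So $\tau<1$ and $Q>0$. Integrating \eqref{eq:id4} gives
\begin{equation}\label{eq:muint}
\frac\mu r=\int_r^\infty\frac{f^2Q}{r'}\,dr'>0 .
\end{equation}
Lastly, $P=\int_r^\infty\tau f^2V\,dr'\leq\tau B$, and hence $T+Q=\lambda P-\tau B\leq(\lambda-1)P$.
\end{proof}

\begin{lemma}[Gradient bounds]\label{lem:gradient}
We have
\begin{equation}\label{eq:modica}
\Gamma\leq f,\qquad \lambda P^2+B^2\leq f^2(U^2+V^2).
\end{equation}
Furthermore, the function $\beta:=2\alpha/r-B=-r(\alpha/r)'$ satisfies
\begin{equation}\label{eq:beta}
0\leq\beta\leq\tfrac12f^2,\qquad \Gamma K\leq2f^2,\qquad \beta\Gamma\leq\alpha f^2 .
\end{equation}
\end{lemma}

\begin{proof}
The first derivative in \eqref{eq:id3} is negative. So is the sum of the two, because $2UV^2<(U^2+V^2)/r$. Integrating from infinity gives \eqref{eq:modica}.

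Next, $(r^2\beta)'=(2a-r^2B)'=r^2f^2V$ lies between $0$ and $rf^2$. Since $f$ is increasing, integrating from zero gives $0\leq\beta\leq\frac12f^2$. It follows from this and \eqref{eq:id1} that
\[
r\Bigl(\frac{f^2V-2\alpha B}r\Bigr)'=-\Lambda f^2V+2\alpha f^2V+2\beta B=-2\sigma f^2V-(f^2-2\beta)B\leq0 .
\]
Hence $2\alpha\Gamma\leq f^2$, and so $\Gamma K=2\alpha\Gamma+\Gamma^2\leq2f^2$. Since $rV+r\alpha=1$, we also obtain
\[
\beta\Gamma=r\beta B+r\beta\,\alpha\Gamma\leq\tfrac r2f^2(B+\beta)=\alpha f^2 . \qedhere
\]
\end{proof}

In particular $\tau$, $\Gamma$ and $K$ are bounded, while $Q$, $T$, $\mu$ and $m$ decay exponentially.

\begin{lemma}[Comparison of $T$ and $Q$]\label{lem:TQ}
We have
\begin{equation}\label{eq:TQ}
-\tfrac16(\lambda-1)f^2\leq T-Q\leq\Lambda\sigma,
\end{equation}
and
\begin{equation}\label{eq:muQ}
\mu\leq Q\Gamma=\sigma(1+\tau)B .
\end{equation}
\end{lemma}

\begin{proof}
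By \eqref{eq:id2} and $U<\frac1r$,
\[
(Q-T)'=-4Q\bigl(\tfrac1r+\Gamma\bigr)+(4U-\Gamma)T+(\lambda-1)f^2U\leq-4U(Q-T)+(\lambda-1)f^2U .
\]
That is, $(f^4(Q-T))'\leq(\lambda-1)f^5f'$. Integrating from zero gives the lower bound in \eqref{eq:TQ}.

For the upper bound, consider
\[
Z:=\Lambda\sigma+Q-T=2\sigma\bigl(\tfrac1r+V\bigr)+B-\lambda P .
\]
By \eqref{eq:ODE} we have $\sigma'=\sigma/r+\sigma^2-Z$. As $\sigma$ is smooth and odd, this shows that $Z\to0$ as $r\to0$. It also gives
\[
Z'=2\bigl(\tfrac1r+V\bigr)(\sigma^2-Z)-2\sigma B+f^2V(\lambda\tau-1).
\]
At a point where $Z<0$, we have $(\lambda\tau-1)B\geq\lambda P-B>2\sigma V$ by \eqref{eq:PB}. Therefore $Z'>2\sigma(f^2V^2-B^2)/B\geq0$ at such a point, by \eqref{eq:modica}. It follows that $Z$ cannot become negative.

Using this upper bound together with $2U\sigma\leq Q$ in \eqref{eq:id2}, we find
\[
Q'\leq-2Q\bigl(\tfrac1r+\Gamma-U\bigr)+2U\sigma\Lambda\leq-(\Lambda+\Gamma)Q+\Lambda Q=-\Gamma Q .
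\]
By \eqref{eq:id1}, the quotient $Q/(rV)$ is thus non-increasing. Hence \eqref{eq:muint} gives
\[
\frac\mu r=\int_r^\infty\frac Q{r'V}\,f^2V\,dr'\leq\frac Q{rV}\,B,
\]
which is \eqref{eq:muQ}.
\end{proof}

\begin{lemma}[Bounds for the stress]\label{lem:Pi}
The function $\Pi:=\frac12f^2(U+V)-\mu$ satisfies
\begin{equation}\label{eq:Pi}
\Pi\geq2\alpha P,\qquad 4\Pi\geq(1+\tau)BK .
\end{equation}
Consequently,
\begin{equation}\label{eq:mQ}
2\sigma m\leq Q,\qquad (4\sigma+K)m\leq2Q .
\end{equation}
\end{lemma}

\begin{proof}
Write $f^2(U+V)/r=(1+\tau)f^2V/r$. By \eqref{eq:id1}, \eqref{eq:id4} and $\sigma(U+V)=Q$,
\begin{equation}\label{eq:Piprime}
-r\Bigl(\frac\Pi r\Bigr)'=\tfrac12f^2\bigl(T+\Lambda(U+V)\bigr)-f^2Q=\tfrac12f^2\bigl(T+K(U+V)\bigr).
\end{equation}
Since $2\beta\leq f^2$ and $P\leq\tau B=\Gamma U$, we have
\[
-r\Bigl(\frac{2\alpha P}r\Bigr)'=2\alpha f^2U+2\beta P\leq f^2KU\leq-r\Bigl(\frac\Pi r\Bigr)' .
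\]
Next, $\Gamma'=\Gamma/r+\Gamma^2-f^2$, so that $-r(K/r)'=2\beta+f^2-\Gamma^2$. By \eqref{eq:beta} and \eqref{eq:Piprime},
\begin{align*}
-r\Bigl(\frac{(1+\tau)BK}r\Bigr)'&=T\,\Gamma K+f^2K(U+V)+(U+V)\,\Gamma\,(2\beta+f^2-\Gamma^2)\\
&\leq2f^2T+f^2K(U+V)+(U+V)f^2(2\alpha+\Gamma)=-4r\Bigl(\frac\Pi r\Bigr)' .
\end{align*}
Integrating these two inequalities from infinity proves \eqref{eq:Pi}.

Now $Q-2\sigma m=2\sigma\Pi/f^2\geq0$. Combining \eqref{eq:muQ} with \eqref{eq:Pi} gives
\[
Km\leq\frac{\sigma(1+\tau)BK}{f^2}\leq\frac{4\sigma\Pi}{f^2}=2(Q-2\sigma m),
\]
which completes the proof of \eqref{eq:mQ}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:profile}(1)]
By the definitions of $\theta$ and $\Pi$,
\begin{equation}\label{eq:pm}
(1-\theta)V=\sigma+m,\qquad (1+\theta)V=U+V-m=\tfrac12(U+V)+\Pi/f^2 .
\end{equation}
The second identity gives $\theta\geq-\frac12$. By \eqref{eq:muint}, the function $\mu/r$ is positive on $[0,\infty)$, including at $r=0$. Hence $b=\mu/f>0$ and $\theta=\tau-\mu/(f^2V)<\tau\leq1$ on $[0,\infty)$. Since $\theta\leq\tau(1)<1$ for $r\geq1$, we get $\sup\theta<1$.
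\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:profile}(2)]
We must show that
\begin{equation}\label{eq:goal}
(V\theta')^2\leq(\lambda-1)(1-\theta^2)f^2V^2 .
\end{equation}
For each sign of $\theta'$, we do so by multiplying two bounds for $|V\theta'|$.

By \eqref{eq:theta} and \eqref{eq:pm},
\begin{equation}\label{eq:upper}
V\theta'\leq Q-2\sigma m\leq\sigma(U+V-m)=\sigma(1+\theta)V\leq(1-\theta^2)V^2 .
\end{equation}
By \eqref{eq:theta} and \eqref{eq:TQ}, we also have $V\theta'\leq Q-T\leq\frac16(\lambda-1)f^2$. Where $\theta'\geq0$, the product of these two bounds gives \eqref{eq:goal}.

It remains to consider points where $\Xi:=-V\theta'=T-Q+\Lambda m$ is positive. By \eqref{eq:TQ} and \eqref{eq:pm},
\begin{equation}\label{eq:Xi1}
\Xi\leq\Lambda(\sigma+m)=(1-\theta)V\Lambda .
\end{equation}
On the other hand, expanding $\Lambda=2\sigma+K$ and using \eqref{eq:mQ},
\[
\Lambda\Xi=2\sigma(T-Q+2\sigma m)+K\bigl(T-Q+(4\sigma+K)m\bigr)\leq2\sigma T+K(T+Q).
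\]
We multiply by $V$ and use $2\sigma VT\leq2QT\leq\frac12(T+Q)^2$, followed by \eqref{eq:PB}. This gives
\[
V\Lambda\Xi\leq(\lambda-1)\Bigl(\tfrac12(\lambda-1)P^2+PB+2\alpha PV\Bigr)\leq(\lambda-1)\Bigl(\tfrac12(\lambda P^2+B^2)+2\alpha PV\Bigr).
\]
By \eqref{eq:modica}, \eqref{eq:Pi} and \eqref{eq:pm}, the last bracket is at most
\[
\tfrac12f^2(U^2+V^2)+V\Pi\leq\tfrac12f^2V(U+V)+V\Pi=(1+\theta)f^2V^2 .
\]
Together with \eqref{eq:Xi1}, this yields $\Xi^2\leq(1-\theta)V\Lambda\Xi\leq(\lambda-1)(1-\theta^2)f^2V^2$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:profile}(3)]
Using $\mu=f^2(U-\theta V)$, and then the bound $\theta'\leq(1+\theta)\sigma$ from \eqref{eq:upper}, we have
\[
g'=-f^2V+\theta f^2U+\tfrac12f^2\theta'+\mu=f^2\bigl(\tfrac12\theta'-(1+\theta)\sigma\bigr)\leq0 .
\]
By \eqref{eq:muprime}, the energy density of the vortex is $\mu'+f^2V^2+B^2$. Since $(rVB)'=-r(f^2V^2+B^2)$,
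\[
\frac{e_\lambda}{2\pi}=\int_0^\infty\bigl(r\mu'-(rVB)'\bigr)\,dr=B(0)-\int_0^\infty\mu\,dr=g[0]. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:profile}(4)]
The decay of $b$ and $\dot b$ follows from that of $m$ and $Q$, by \eqref{eq:theta}. Since $(\log rV)'=-\Gamma\geq-f$ and $rV\to1$ as $r\to0$, we have $rV\geq e^{-s(r)}$. For $r\geq1$ we have $f^2Q\geq f(1)^2(1-\tau(1)^2)V^2$. Restricting the integral in \eqref{eq:muint} to $[r,r+1]$ therefore gives $b\geq\mu\gtrsim(1+s)^{-2}e^{-2s}$ for $r\geq1$. The bound for $\cW$ follows by integration.
\end{proof}

\section{Distance functions}\label{sec:distance}

Throughout this section, $\varrho$ is a smooth positive function on $\R^2$ which equals $1$ outside a compact set. We write $\dist_\varrho$ for the distance of the complete metric $\varrho^2|dx|^2$. All derivatives and integrals remain Euclidean. Given a finite non-empty set $S$ of \textit{sources} and \textit{initial values} $s_p\geq0$, we consider
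\begin{equation}\label{eq:u}
u(x):=\min_{p\in S}\bigl(s_p+\dist_\varrho(x,p)\bigr).
\end{equation}
This function is Lipschitz, $u=|x|+O(1)$, and $|\nabla u|=\varrho$ at every point of differentiability outside $S$. As before, $\nu:=\nabla u/\varrho$. Let
\[
\mathsf n(s):=\text{the number of connected components of }\{u<s\}.
\]
A minimising geodesic joins $x$ to a source realising \eqref{eq:u} without leaving $\{u\leq u(x)\}$. Hence every component of $\{u<s\}$ contains a source, and $\mathsf n$ is a step function bounded by $\#S$.

\subsection{The Gauss-Bonnet inequality}

As our sources have different initial values, we give a complete proof of the required form of the Fiala-Hartman inequality.

\begin{proposition}[Integrated Fiala-Hartman inequality]\label{prop:GB}
Let $\psi\in C^1([0,\infty))$ be non-negative, and suppose that $\psi$ and $\dot\psi$ decay exponentially. Then
\begin{equation}\label{eq:GB}
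I(\psi):=\int_{\R^2}\bigl(\dot\psi(u)\,\varrho^2+\psi(u)\,\nu\cdot\nabla\varrho\bigr)\,dx+2\pi\int_0^\infty\psi(s)\,\mathsf n(s)\,ds\geq0 .
\end{equation}
\end{proposition}

\begin{proof}
The distance from a point $p$ is locally semi-concave away from $p$ \cite{MantegazzaMennucci}, and its square is smooth near $p$. Semi-concavity is preserved under minima. Hence, on each bounded set, there is a constant $C$ such that
\begin{equation}\label{eq:semiconcave}
\nabla^2u\leq\Theta\,\mathrm{Id}\quad\text{away from }S,\qquad \Theta(x):=C\sum_{p\in S}|x-p|^{-1},
\end{equation}
in the sense of distributions. Since $u$ is Lipschitz, the inequality $\Delta u\leq2\Theta$ extends across $S$. Let $u_\varepsilon:=u*\eta_\varepsilon$, where $\eta$ is a mollifier which is supported in the closed unit disc and positive in its interior. Then $u_\varepsilon\to u$ uniformly.

\smallskip
\textit{Step 1. If $\mathcal K\subset\R^2\setminus S$ is compact and $\varepsilon$ is small, then $u_\varepsilon$ has no local minimum in $\mathcal K$.}
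Suppose that $x_k\to x\in\mathcal K$ are local minima of $u_{\varepsilon_k}$, with $\varepsilon_k\to0$. The functions $y\mapsto(u(x_k+\varepsilon_ky)-u(x_k))/\varepsilon_k$ are uniformly Lipschitz on $\{|y|<2\}$, with Hessians bounded above by $O(\varepsilon_k)$. A subsequence converges uniformly to a concave function $\bar u$, and the gradients converge almost everywhere. Thus $|\nabla\bar u|=\varrho(x)>0$ almost everywhere. We also have $\nabla(\bar u*\eta)(0)=0$ and $\Delta(\bar u*\eta)(0)\geq0$. As $\bar u$ is concave, the second condition forces it to be affine on the unit disc. The first then forces it to be constant there, a contradiction.

\smallskip
\textit{Step 2. The inequality holds if $\supp\psi$ is compact and disjoint from the finite set $u(S)$.}
Choose small closed discs around the sources whose images under $u$ avoid $\supp\psi$. Let $s\in\supp\psi$. For small $\varepsilon$, independently of $s$, the disc around $p$ is contained in $\{u_\varepsilon<s\}$ if $u(p)<s$, and is disjoint from that set otherwise. Every component of $\{u_\varepsilon<s\}$ contains a local minimum of $u_\varepsilon$. By Step 1, it therefore contains a source with $u(p)<s$. Two sources joined by a path in $\{u<s\}$ are joined by the same path in $\{u_\varepsilon<s\}$ once $\varepsilon$ is small. Thus the number $\mathsf n_\varepsilon(s)$ of components of $\{u_\varepsilon<s\}$ satisfies
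\begin{equation}\label{eq:components}
\mathsf n_\varepsilon(s)\leq\#S,\qquad \limsup_{\varepsilon\to0}\mathsf n_\varepsilon(s)\leq\mathsf n(s).
\end{equation}

Where $\nabla u_\varepsilon\neq0$, let $\nu_\varepsilon:=\nabla u_\varepsilon/|\nabla u_\varepsilon|$ and $J_\varepsilon:=\nabla^2u_\varepsilon(\nu_\varepsilon,\nu_\varepsilon)$. Then
\[
\Delta u_\varepsilon=J_\varepsilon+\kappa_\varepsilon|\nabla u_\varepsilon|,
\]
where $\kappa_\varepsilon=\Div\nu_\varepsilon$ is the curvature of the level curve. On the critical set, $\nabla^2u_\varepsilon=0$ almost everywhere, and we put $J_\varepsilon:=0$. For a regular value $s$, the total curvature of $\{u_\varepsilon=s\}$ is $2\pi$ times the Euler characteristic of the planar domain $\{u_\varepsilon\leq s\}$. It is therefore at most $2\pi\mathsf n_\varepsilon(s)$. Integration by parts, the coarea formula and Sard's theorem give
\begin{equation}\label{eq:GBeps}
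\begin{split}
\int_{\R^2}\bigl(\dot\psi(u_\varepsilon)|\nabla u_\varepsilon|^2+\psi(u_\varepsilon)J_\varepsilon\bigr)\,dx
&=-\int_0^\infty\psi(s)\int_{\{u_\varepsilon=s\}}\kappa_\varepsilon\,d\mathcal H^1\,ds\\
&\geq-2\pi\int_0^\infty\psi(s)\,\mathsf n_\varepsilon(s)\,ds .
\end{split}
\end{equation}

By Alexandrov's theorem, for almost every $x$ there is a symmetric matrix $M$ such that $\nabla u(y)=\nabla u(x)+M(y-x)+o(|y-x|)$ as $y\to x$ through points of differentiability. At such a point, $\nabla u_\varepsilon\to\nabla u$ and $\nabla^2u_\varepsilon\to M$. Moreover $|\nabla u|=\varrho$ implies $M\nu=\nabla\varrho$. Hence $J_\varepsilon\to\nu\cdot\nabla\varrho$ almost everywhere. The functions $\psi(u_\varepsilon)$ are supported in a fixed compact subset of $\R^2\setminus S$, on which $J_\varepsilon$ is uniformly bounded above by \eqref{eq:semiconcave}. Fatou's lemma yields
\[
\limsup_{\varepsilon\to0}\int_{\R^2}\psi(u_\varepsilon)J_\varepsilon\,dx\leq\int_{\R^2}\psi(u)\,\nu\cdot\nabla\varrho\,dx .
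\]
The first term in \eqref{eq:GBeps} converges by dominated convergence. Applying Fatou's lemma and \eqref{eq:components} to the last term, we obtain $I(\psi)\geq0$.

\smallskip
\textit{Step 3. The general case.}
By the exponential decay we may assume that $\psi$ has compact support. Let $0\leq\chi_\delta\leq1$ be a smooth function which equals $1$ near $u(S)$ and is supported within distance $\delta$ of that set. Apply Step 2 to $(1-\chi_\delta)\psi$, and test the inequality $\Delta u\leq2\Theta$ against $(\chi_\delta\psi)(u)$. This gives
\[
I(\psi)\geq I(\chi_\delta\psi)\geq-\int_{\R^2}(\chi_\delta\psi)(u)\,\bigl(2\Theta+|\nabla\varrho|\bigr)\,dx .
\]
The level sets of $u$ have measure zero, because $\nabla u\neq0$ almost everywhere. Since $\Theta$ is locally integrable, the right-hand side tends to zero with $\delta$.
\end{proof}

\subsection{Choice of the initial values}

We will take the zeros of positive index as sources. If there are no zeros of negative index, all initial values can be zero. In general some of the sources must be delayed.

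\begin{proposition}[Counting components]\label{prop:matching}
Let $\cZ_+,\cZ_-\subset\R^2$ be disjoint finite sets with $\#\cZ_+-\#\cZ_-=N\geq1$. There are an injection $\iota:\cZ_-\to\cZ_+$ and a function $u$ of the form \eqref{eq:u}, with $S=\cZ_+$, such that the following holds. Write $\cZ_+\setminus\iota(\cZ_-)=\{x_1,\dots,x_N\}$. Then
\begin{equation}\label{eq:order}
u(x_i)=0\quad\text{for all }i,\qquad u(\iota(q))\leq u(q)\quad\text{for all }q\in\cZ_-,
\end{equation}
and, for every $s>0$,
\begin{equation}\label{eq:count}
\mathsf n(s)\leq\#\{p\in\cZ_+:u(p)<s\}-\#\{q\in\cZ_-:u(q)<s\}-\tfrac12\mathsf k(s).
\end{equation}
Here $\mathsf k(s)$ is the number of indices $i$ such that $\dist_\varrho(x_i,x_j)<2s$ for some $j\neq i$.
\end{proposition}

\begin{proof}
Choose $\iota$ to minimise $\sum_q\dist_\varrho(q,\iota(q))$, and call the unmatched points $x_i$ the \textit{roots}. Form a directed graph on $\cZ_+$ as follows. For each $q\in\cZ_-$ and each $p\in\cZ_+\setminus\{\iota(q)\}$, draw an arc $p\to\iota(q)$ of length
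\[
\dist_\varrho(p,q)-\dist_\varrho(\iota(q),q).
\]
Consider a simple directed cycle, or a simple directed path starting at a root. Matching $q$ with $p$ for each of its arcs $p\to\iota(q)$ produces another injection, and changes the cost by the total length. By minimality, this length is non-negative.

Let $s_p$ be the least length of a directed walk from a root to $p$. By the above, it is attained and non-negative, and $s_p=0$ at the roots. Define $u$ by \eqref{eq:u}. Appending an arc to a shortest walk shows that
\[
s_{\iota(q)}+\dist_\varrho(\iota(q),q)\leq s_p+\dist_\varrho(p,q)\qquad\text{for all }p\in\cZ_+,\ q\in\cZ_- .
\]
Among the shortest walks to $\iota(q)$, take one with the fewest arcs, and let $p(q)$ be its penultimate vertex. Then
\begin{equation}\label{eq:tight}
u(q)=s_{\iota(q)}+\dist_\varrho(\iota(q),q)=s_{p(q)}+\dist_\varrho(p(q),q).
\end{equation}
Since $0\leq u(p)\leq s_p$, this proves \eqref{eq:order}. The least number of arcs in a shortest walk is smaller for $p(q)$ than for $\iota(q)$. Hence the edges $\{p(q),\iota(q)\}$, $q\in\cZ_-$, form a forest on $\cZ_+$ with exactly one root in each tree.

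Fix $s>0$, and consider the vertices $p\in\cZ_+$ with $u(p)<s$. Every component of $\{u<s\}$ contains one of them. If $u(q)<s$, then by \eqref{eq:tight} the minimising geodesics from $q$ to $\iota(q)$ and to $p(q)$ lie in $\{u<s\}$. The corresponding edge thus joins two vertices in the same component. Likewise, two roots with $\dist_\varrho(x_i,x_j)<2s$ lie in the same component. These pairs of roots form a graph with $\mathsf k(s)$ non-isolated vertices, which contains a forest with at least $\frac12\mathsf k(s)$ edges. Adding these edges to the previous ones creates no cycle, since distinct roots belonged to distinct trees. The number of trees in the resulting forest is the number of vertices minus the number of edges, and it is at least $\mathsf n(s)$. This proves \eqref{eq:count}.
\end{proof}

\section{Proof of the energy bound}\label{sec:proof}

\subsection{Tame configurations}

Let $(A,\phi)$ be tame, with degree $N\geq1$. To remove the degeneracy of the metric at the zeros, fix $\zeta\in C_c^\infty(\R^2)$ with $0\leq\zeta\leq1$ and $\zeta=1$ near $\cZ$, and set
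\[
\varrho:=(\rho^2+\delta^2\zeta)^{1/2},\qquad 0<\delta\leq1 .
\]
Then $\varrho$ is smooth, positive, and equal to $1$ outside a compact set. We have $0\leq\varrho-\rho\leq\delta$, and $\nabla\varrho$ is bounded uniformly in $\delta$. Let $u$ and $x_1,\dots,x_N$ be given by Proposition \ref{prop:matching}, and define $w$ and $h$ by \eqref{eq:h}. All of these depend on $\delta$. Put $\ell_i:=\min_{j\neq i}|x_i-x_j|$, with the convention that $\ell_1=\infty$ and $\cW(\infty)=0$ if $N=1$.

\begin{proposition}[Energy bound with remainder]\label{prop:remainder}
For a fixed tame configuration of degree $N\geq1$, we have, as $\delta\to0$,
\begin{equation}\label{eq:remainder}
\cE[A,\phi]\geq Ne_\lambda+\sum_{i=1}^N\cW\bigl(\|\varrho\|_{L^\infty}\ell_i\bigr)+\tfrac12\int_{\R^2}\Bigl((1-\theta[u]^2)\,w^2+(F-h)^2\Bigr)\,dx-o(1).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:gradh} and Proposition \ref{prop:profile}, the vector field $\nabla h/\varrho$ is bounded uniformly in $\delta$. The functions $w$, $h$ and $\nabla h$ decay exponentially, so all integrals below converge. We have, pointwise,
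\begin{align*}
\tfrac12\rho^2|Y|^2&\geq-\rho Y\cdot\frac{\nabla h}\varrho-\frac{|\nabla h|^2}{2\varrho^2}\geq-Y\cdot\nabla h-\frac{|\nabla h|^2}{2\varrho^2}-O(\delta)|Y|,\\
\tfrac12F^2&=Fh-\tfrac12h^2+\tfrac12(F-h)^2 .
\end{align*}
We insert these into the energy by means of \eqref{eq:polar}, recalling that $Y\in L^1$. By dominated convergence, replacing $\rho$ with $\varrho$ in the terms $|\nabla\rho|^2$ and $(1-\rho^2)^2$ changes the integral by $o(1)$. Next we apply \eqref{eq:flux}, noting that $h(z)=c[u(z)]+O(\delta^2)$ at each zero, and then Proposition \ref{prop:calibration}. Denoting by $\mathcal R$ the integral term in \eqref{eq:remainder}, we arrive at
\begin{align*}
\cE[A,\phi]&\geq2\pi\sum_{z\in\cZ}n_z\,c[u(z)]+\int_{\R^2}\bigl(\dot b[u]\,\varrho^2+b[u]\,\nu\cdot\nabla\varrho\bigr)\,dx+\mathcal R-o(1)\\
&\geq2\pi\sum_{z\in\cZ}n_z\,c[u(z)]-2\pi\int_0^\infty b[s]\,\mathsf n(s)\,ds+\mathcal R-o(1),
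\end{align*}
where the second line is Proposition \ref{prop:GB} with $\psi=b$. Since $b>0$, we may insert \eqref{eq:count}. By the definition of $g$ in \eqref{eq:coeff}, this gives
\[
\cE[A,\phi]\geq2\pi\sum_{z\in\cZ}n_z\,g[u(z)]+\pi\int_0^\infty b[s]\,\mathsf k(s)\,ds+\mathcal R-o(1).
\]
By \eqref{eq:order} and Proposition \ref{prop:profile}(3),
\[
2\pi\sum_{z\in\cZ}n_z\,g[u(z)]=2\pi Ng[0]+2\pi\sum_{q\in\cZ_-}\bigl(g[u(\iota(q))]-g[u(q)]\bigr)\geq Ne_\lambda .
\]
Finally, $\dist_\varrho(x_i,x_j)\leq\|\varrho\|_{L^\infty}|x_i-x_j|$, so $\mathsf k(s)\geq\#\{i:\|\varrho\|_{L^\infty}\ell_i<2s\}$. This produces the sum in \eqref{eq:remainder}.
\end{proof}

\subsection{General configurations}

Let $(A,\phi)$ be a finite-energy configuration of degree $N\geq1$, and let $(A_k,\phi_k)$ be given by Lemma \ref{lem:approx}. For each $k$, choose $\delta_k\leq1/k$ so small that the error term in \eqref{eq:remainder} is at most $1/k$. We attach the index $k$ to the resulting objects.

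\begin{proof}[Proof of the inequality in Theorem \ref{thm:main}]
The sum and the integral in \eqref{eq:remainder} are non-negative, so $\cE[A_k,\phi_k]\geq Ne_\lambda-1/k$. Letting $k\to\infty$ gives \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:repulsion}]
Here $|\phi_k|\to|\phi|$ uniformly. Hence $\|\varrho_k\|_{L^\infty}\to1$, and the zeros of $\phi_k$ stay in a bounded set. Along a subsequence, the $N$ roots converge to zeros $x_1,\dots,x_N$ of $\phi$. Since $\cW$ is continuous, \eqref{eq:remainder} gives in the limit
\[
\cE[A,\phi]\geq Ne_\lambda+\sum_{i=1}^N\cW(\ell_i).
\]
We conclude by Proposition \ref{prop:profile}(4).
\end{proof}

\subsection{The case of equality}

\begin{proof}[Proof of the rigidity in Theorem \ref{thm:main}]
Suppose that $\cE[A,\phi]=Ne_\lambda$, where $N=\deg[A,\phi]\geq1$. The vorticity is the curl of $A+\Im(\overline\phi\,\bfD\phi)$, so compactly supported perturbations do not change the degree. By \eqref{eq:main}, the configuration is thus a weak critical point of $\cE$. After a gauge transformation it is smooth, by elliptic regularity in Coulomb gauge \cite[Chapter V]{JaffeTaubes}.

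We may then assume that $\varrho_k\to\rho$ and $F_k\to F$ locally uniformly. By \eqref{eq:remainder} and Proposition \ref{prop:profile}(1), both $w_k$ and $F_k-h_k$ tend to zero in $L^2$. In view of \eqref{eq:h}, this means that
\begin{equation}\label{eq:limit}
\varrho_k^2-f[u_k]^2\to0,\qquad F_k-B[u_k]\to0\qquad\text{in }L^2(\R^2).
\end{equation}
The functions $u_k\geq0$ are locally uniformly Lipschitz. Along a subsequence they converge locally uniformly, either to $+\infty$ or to a function $u$ with $|\nabla u|\leq\rho$. In the first case \eqref{eq:limit} gives $\rho\equiv1$, hence $\omega\equiv0$, which contradicts $N\geq1$. So the second case occurs. Define a continuous function $R\geq0$ by $s(R(x))=u(x)$. By \eqref{eq:limit},
\[
\rho=f(R),\qquad F=B(R).
\]
In particular, $R$ and $u$ are smooth on the non-empty open set $\Omega:=\{\rho>0\}=\{R>0\}$.

Let $D\subset\Omega$ be a closed disc with centre $x$ and radius $\varepsilon$. For large $k$ it contains no zero of $\phi_k$. Following a minimising geodesic from $x$ towards a source realising \eqref{eq:u}, we find
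\[
\min_{\partial D}u_k\leq u_k(x)-\varepsilon\min_D\varrho_k .
\]
Letting $k\to\infty$ and then $\varepsilon\to0$ gives $|\nabla u|\geq\rho$. Therefore $|\nabla u|=\rho$, that is, $|\nabla R|=1$ on $\Omega$.

The second equation in \eqref{eq:EL} now gives $Y=V(R)\nabla R$. Comparing the first with the same equation for the unit vortex, we obtain $f'(R)\Delta R=f'(R)/R$. So $\nabla^2R$ annihilates $\nabla R$ and has trace $1/R$. In two dimensions this means that $\nabla^2(\frac12R^2)=\mathrm{Id}$. On a component $\Omega_0$ of $\Omega$, it follows that $R\nabla R=x-x_0$ for some point $x_0$, and so $R=|x-x_0|$. As $R$ is positive on $\Omega_0$ and vanishes on its boundary, $\Omega_0=\R^2\setminus\{x_0\}$.

After a translation, $(A,\phi)$ therefore has the same $\rho$, $v$ and $F$ as the unit vortex. Then $A=A^1+d\chi$ for a smooth function $\chi$. The quotient $e^{-i\chi}\phi/\phi^1$ has modulus one and zero phase gradient on $\R^2\setminus\{0\}$, so it is constant. Hence $(A,\phi)$ is gauge-equivalent to the unit vortex, and $N=1$. Conversely, the three configurations listed in the theorem give equality by the definition of $e_\lambda$.
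\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:JT}]
Let $N\geq1$ and $\varepsilon>0$. By Lemma \ref{lem:approx}, there is a tame configuration $(A,\phi)$ of degree one with energy at most $e_\lambda+\varepsilon$. For sufficiently distant points $y_1,\dots,y_N$, consider
\[
\Bigl(\sum_{i=1}^NA(\cdot-y_i),\ \prod_{i=1}^N\phi(\cdot-y_i)\Bigr).
\]
Near any point, all but at most one of the translates are pure gauge, so the energy densities and the vorticities add. This configuration has degree $N$ and energy at most $N(e_\lambda+\varepsilon)$. The remaining assertions are contained in Theorem \ref{thm:main}.
\end{proof}

\appendix
\section{Approximation of finite-energy configurations}\label{sec:approx}

\begin{proof}[Proof of Lemma \ref{lem:approx}]
Write $\mathsf e$ for the energy density, and note that $|\omega|\lesssim\mathsf e$. On a disc, the embedding $H^1\subset L^4$ shows that $\mathsf e$ and $\omega$ depend continuously in $L^1$ on $(A,\phi)\in H^1$. Choose a smooth configuration $(\hat A,\hat\phi)$ whose energy density and vorticity are within $1/k$ of those of $(A,\phi)$ in $L^1(\{|x|<k+1\})$. If $(A,\phi)$ is smooth, take it itself. Below, $o(1)$ refers to $k\to\infty$.

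The energy of $(\hat A,\hat\phi)$ in $\{k<|x|<k+1\}$ is $o(1)$. Hence there is $R\in(k,k+1)$ with
\[
\int_{|x|=R}\hat{\mathsf e}\,d\mathcal H^1=o(1).
\]
On this circle, $1-\hat\rho$ is $o(1)$ in $H^1$, and so it is $o(1)$ uniformly. For small $\varepsilon>0$, depending on $k$, we then have $\hat\rho=1+o(1)$ on $\{R-2\varepsilon\leq|x|\leq R\}$.

Let $\Psi(x):=\gamma(|x|)\,x/|x|$, where $\gamma$ is smooth, $0\leq\gamma'\leq1$, $\gamma(r)=r$ for $r\leq R-\varepsilon$, and $\gamma(r)=R$ for $r\geq R+\varepsilon$. Let $0\leq\zeta\leq1$ be a smooth cut-off with $\zeta=1$ for $|x|\leq R$, $\zeta=0$ for $|x|\geq R+1$, and $|\nabla\zeta|\leq2$. We keep $(\hat A,\hat\phi)$ for $|x|\leq R-2\varepsilon$, and elsewhere we set
\[
\tilde\phi:=\bigl(1+\zeta\,(\hat\rho\circ\Psi-1)\bigr)\,\frac{\hat\phi\circ\Psi}{\hat\rho\circ\Psi},\qquad
\tilde A:=\Psi^*\hat A+(1-\zeta)\Psi^*\hat v .
\]
This defines a smooth configuration on $\R^2$. In the outer region we have $\tilde v=\zeta\Psi^*\hat v$, and hence $d\tilde A=\zeta\Psi^*d\hat A-d\zeta\wedge\Psi^*\hat v$. Since $\Psi$ is $1$-Lipschitz, it follows that $\tilde{\mathsf e}\lesssim\hat{\mathsf e}\circ\Psi$ there, and $\tilde{\mathsf e}=0$ for $|x|\geq R+1$. If $\varepsilon$ is small enough, the energy in the outer region is therefore $o(1)$.

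Finally, set $(A_k,\phi_k):=(\tilde A,\tilde\phi-y\zeta)$, where $y\in\C$ is a regular value of $\tilde\phi$. By Sard's theorem we can take $|y|\leq1/k$, and so small that the energy density and the vorticity change by $o(1)$ in $L^1$. For large $k$, all zeros of $\phi_k$ lie in $\{|x|<R\}$, where $\zeta=1$. They are thus non-degenerate, and $(A_k,\phi_k)$ is tame.

By construction, the energies and the degrees converge to those of $(A,\phi)$. The degrees are integers by Lemma \ref{lem:flux}, so they equal $\deg[A,\phi]$ for large $k$. If $(A,\phi)$ is smooth, then $(A_k,\phi_k)=(A,\phi-y)$ for $|x|\leq R-2\varepsilon$, while $|\phi_k|=1+o(1)$ elsewhere. This gives the last two assertions.
\end{proof}

\end{document}
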